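# Unique continuation fails for smooth anisotropic elasticity and for a dense set of elliptic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, fully symmetric, strongly convex elasticity tensor on $\mathbb R^3$ whose elasticity operator has a compactly supported eigenfunction. We prove that unique continuation fails for a $C^\infty$-dense set of elasticity tensors, and for a dense set of elliptic systems in three variables whenever the characteristic determinant has degree greater than two. We deduce that Calderón projections can jump along analytic families of symmetric operators. We also disprove the conjecture of Booß-Bavnbek and Lesch that the inner index vanishes.

## 1. Introduction

All coefficients are $C^\infty$. An operator has the *unique continuation property* (UCP) if every solution on a connected open set that vanishes on a nonempty open subset vanishes identically. For an elliptic operator $A$ on a compact manifold with boundary, $Z_0(A)$ denotes the space of *inner solutions*, the solutions with zero Cauchy data.

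Booß-Bavnbek, Deng, Zhou and Zhu [BDZZ] proved that the orthogonal Calderón projection varies continuously in a continuous family of elliptic operators, provided $\dim Z_0(A)$ and $\dim Z_0(A^t)$ are constant. Such hypotheses run through the theory of Cauchy data spaces and spectral flow [BL, BLZ]. They hold automatically when $A$ and $A^t$ have the UCP. The underlying question is how far the UCP extends beyond Laplace and Dirac operators.

The basic test case is linear elasticity. Let $\mathbb S$ be the space of real symmetric $3\times3$ matrices, with inner product $X:Y$. An *elasticity tensor* is a smooth field $C$ of symmetric positive definite linear maps $\mathbb S\to\mathbb S$. Put
$$\mathcal Eu=\tfrac12(\nabla u+\nabla u^T),\qquad L_Cu=\operatorname{div}(C\,\mathcal Eu).$$

### Previously known results

* The UCP holds for real scalar second-order elliptic operators and operators of Dirac type [Ar, BL], and for elliptic operators with simple characteristics [Ca].
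* Pliś [P] constructed particular smooth higher-order elliptic equations without the UCP, including ones with compactly supported solutions. Alinhac [Al] proved general non-uniqueness theorems for scalar operators perturbed by a complex potential. Filonov [F] obtained compactly supported eigenfunctions of scalar second-order operators, necessarily with non-Lipschitz coefficients.
* In elasticity the UCP holds for isotropic media [DR, AM], in the plane under generic assumptions [NW], and under a diagonalizability assumption [HLNS]. I know of no previous counterexample. The anisotropic problem is recorded as open in [Sc] (September 2026), even with rough coefficients allowed.
* L. Schwartz asked in 1956 whether unique continuation for $A$ implies it for $A^t$; see [BL, §4]. Booß-Bavnbek and Lesch conjectured that the *inner index* $\dim Z_0(A)-\dim Z_0(A^t)$ vanishes for first-order elliptic operators [BL, Conjecture 4.8].

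### New results

Consider the following classes of operators on an open subset of $\mathbb R^3$. Throughout, $d$ is the order and $m\times m$ is the size of the system.

* **(E)** The operators $L_C+q$, where $C$ is an elasticity tensor and $q$ is a fixed real function, possibly $0$.
* **(G)** All elliptic systems with given $m,d$, where $md\ge4$. The coefficients may be complex, or may be required to be real.
* **(S)** All formally symmetric complex first-order elliptic systems with given $m\ge4$.

**Theorem A.** *Let $A$ belong to one of these classes, and let $O$ be a nonempty open subset of its domain. There are operators $\tilde A$ in the same class, arbitrarily $C^\infty$-close to $A$ and equal to $A$ outside a compact subset of $O$, that do not have the UCP. More precisely, on some ball in $O$ the equation $\tilde Au=0$ has a smooth solution whose support is exactly one closed side of a smooth surface through the centre.*

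This includes static elasticity arbitrarily close to a homogeneous isotropic medium. Since the statement is local, it also applies to every symmetric Dirac-type operator of rank at least four on a $3$-manifold.

The condition $md\ge4$ is sharp. In three variables the characteristic roots split equally between the two half-planes, so $md$ is even. If $md=2$, the roots are simple and Calderón's theorem gives the UCP.

**Theorem B.** *Let $C_\infty$ be a constant elasticity tensor, $B\subset\mathbb R^3$ a ball, and $\omega>0$. There are an elasticity tensor $C$ on $\mathbb R^3$ equal to $C_\infty$ outside $B$, an open solid torus $\Omega\Subset B$, and $u\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ such that*
$$-L_Cu=\omega^2u,\qquad \operatorname{supp}u=\overline\Omega,\qquad \mathcal Eu\ne0\ \text{ everywhere in }\Omega .$$

Thus a smooth compactly supported inhomogeneity can create an embedded eigenvalue. Repeating it periodically gives a smooth periodic elastic medium with an eigenvalue of infinite multiplicity, so its spectrum is not absolutely continuous.

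**Theorem C.**

*(a) Let $C,\Omega,\omega$ be as in Theorem B. There are elasticity tensors $C^\epsilon$, real-analytic in $\epsilon$, with $C^0=C$ and $C^\epsilon=C$ near $\partial\Omega$, such that the orthogonal Calderón projections of $L_{C^\epsilon}+\omega^2$ on $\overline\Omega$ are not strongly continuous on $L^2$ at $\epsilon=0$.*

*(b) For $(m,d)=(4,1)$ and for $(m,d)=(1,4)$ there are a real elliptic operator $A$ on $\mathbb R^3$ and a solid torus $\Omega$ with the following properties. The equation $Au=0$ has a smooth solution with support $\overline\Omega$. On every connected open set containing $\overline\Omega$, a solution of $A^tv=0$ that vanishes on a nonempty open subset is zero.*

Part (a) shows that the dimension hypothesis in [BDZZ] cannot be dropped. In part (b) the inner index on a large ball is positive, which disproves [BL, Conjecture 4.8]. Part (b) also answers Schwartz's question negatively in the formulation of [BL], where solutions are defined on the whole manifold. I do not settle the version of that question for arbitrary small open sets, and I make no claim about plane elasticity.

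### Method

Double complex characteristics are the source of non-uniqueness in [P, Al]. We show that in three variables they are topologically unavoidable, and that a small perturbation gives them a nonzero *shear*. Shear allows wave packets of Hörmander's type [H, Ch. VI] to fit below the weight $\exp(-e^{1/t})$. A random sum of these packets has nowhere vanishing strain, so its error can be absorbed into the elasticity tensor. For Theorem B we fill in the interior using corrugations in the spirit of Nash [N].

## 2. Sheared double characteristics

The dot product is complex bilinear, vectors are identified with $1$-forms, and $\mathrm d$ is the exterior derivative. For $A=\sum_{|\alpha|\le d}A_\alpha\partial^\alpha$ put
$$P(x,\zeta)=\sum_{|\alpha|=d}A_\alpha(x)\zeta^\alpha,\qquad p=\det P,\qquad \mathcal X_x=\{p(x,\cdot)=0\}\subset\mathbb{CP}^2 .$$

By ellipticity, $\mathcal X_x$ has no real point. So each $\zeta\in\mathcal X_x$ has independent real and imaginary parts. It lies on exactly one *real line* $\{a\cdot\zeta=0\}$, where $a\in\mathbb R^3\setminus0$.

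Call $\mathcal X_x$ *nonsingular* if $p_\zeta\neq0$ on it. Then $p(x,\cdot)$ is irreducible and $\mathcal X_x$ is connected. By Jacobi's formula, $\ker P$ is one-dimensional at each of its points.

**Definition.** The operator $A$ is *sheared* on an open set $U$ if all $\mathcal X_x$, $x\in U$, are nonsingular and there are a smooth map $\zeta_0:U\to\mathbb C^3\setminus0$, a smooth real unit vector field $a$, and an integer $k\ge2$ such that:

1. the real line $a(x)\cdot\zeta=0$ meets $\mathcal X_x$ at $\zeta_0(x)$ with multiplicity exactly $k$;
2. $(\iota_a\mathrm d\zeta_0)\wedge\zeta_0$ vanishes nowhere.

A smooth real function $t$ on $U$ is *adapted* if $a\cdot\nabla t=0$ and $\nabla t\ne0$.

Since $a\cdot\zeta_0=0$, condition 2 is unchanged when $\zeta_0$ is multiplied by a nowhere vanishing complex function.

For each class, let $\mathcal V$ be the real vector space of constant leading coefficients. In case (E) it consists of all symmetric maps $\mathbb S\to\mathbb S$. Let $\mathcal V_+$ be the open subset of elliptic elements, or of positive definite elements in case (E).

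The group $GL_3(\mathbb R)$ acts on $\mathcal V_+$ by $(G\cdot P)(\zeta)=P(G^T\zeta)$, and in case (E) by $(G\cdot C)X=G\,C(G^TXG)\,G^T$. In both cases the curve is moved by $(G^T)^{-1}$.

**Lemma 1.** *For a dense open set of elements of $\mathcal V_+$ the curve $\mathcal X$ is nonsingular. Every such curve has a real tangent line.*

*Proof.* Fix $\zeta\in\mathbb C^3\setminus0$. Evaluation at $\zeta$ maps the complex span of the symbols onto all $m\times m$ matrices in cases (G) and (S). In case (E) it maps onto all symmetric matrices, because $b\mapsto \zeta b^T+b\zeta^T$ is injective.

By parametric transversality, almost every $P$ in this span is transverse on $\mathbb C^3\setminus0$ to each stratum of matrices of fixed rank. The strata of corank at least two have complex codimension at least three. Their preimages are therefore discrete and conic, hence empty. Transversality to the corank-one stratum gives $p_\zeta\ne0$.

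So the discriminant of $p$ is a nonzero polynomial on the complex span, and hence on $\mathcal V$. This proves the first claim.

Suppose no real line is tangent to $\mathcal X$. Send each point of $\mathcal X$ to the real line through it. This is a covering $\mathcal X\to\mathbb{RP}^2$ with $md\ge4$ sheets. But $\mathcal X$ is connected and $\pi_1(\mathbb{RP}^2)$ has order two, a contradiction. ∎

**Lemma 2.** *In each class, an arbitrarily $C^\infty$-small perturbation with compact support in $O$ makes $A$ sheared near a point $x_0\in O$. Near $x_0$ there is then an adapted function with $t(x_0)=0$.*

*Proof.* By Lemma 1 and semialgebraic choice, we can select a real tangent line and a point of tangency as a semialgebraic function on a dense subset of $\mathcal V_+$. Semialgebraic functions are smooth on a dense open set [BCR]. So on a dense open set the selection is smooth and its intersection multiplicity is locally constant.

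Perturb $A$ so that its leading coefficients at $x_0$ lie in this set. Condition 1 then holds near $x_0$. In case (S), here and below, we adjust the zero-order term to preserve symmetry.

Let $\nu=\operatorname{Re}\zeta_0(x_0)$. Choose $\beta\in C_c^\infty(O)$ with $\beta(x_0)=0$ and $\nabla\beta(x_0)=\nu$. Act on the leading coefficients at $x$ by the rotation $R(x)=\exp(\epsilon\beta(x)\,\nu\times\cdot)$. This replaces $\zeta_0,a$ by $R\zeta_0,Ra$.

At $x_0$ we have $\nu\times\zeta_0=ca$ with $c\ne0$. Hence $\mathrm d\zeta_0$ changes there by $\epsilon c\,\nu\wedge a$, and the form in condition 2 changes by $-\epsilon c\,\nu\wedge\zeta_0$. Since $\nu\wedge\zeta_0\ne0$, condition 2 holds near $x_0$ for all but at most one $\epsilon$. Finally, take for $t$ a local first integral of the new field $a$. ∎

**Lemma 3.** *If $\mathcal V_+\ne\emptyset$, there is a real-analytic map $\mathbb R^3\to\mathcal V_+$ such that any operator with these leading coefficients is sheared near the boundary of a solid torus $\Omega=\{t>0\}$, with $t$ adapted.*

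*Proof.* By Lemma 1 and the $GL_3$ action, some $P_*\in\mathcal V_+$ has a nonsingular curve tangent to $\{\zeta_3=0\}$ at $(1,2i,0)$.

On $S^3\subset\mathbb C^2$ take the left-invariant orthonormal coframe with $\mathrm d\theta_1=-2\theta_2\wedge\theta_3$ and cyclically. Choose it so that the dual field $X_3$ generates the Hopf action. The function $t=|z_1|^2-\frac12$ is a first integral of $X_3$.

Project stereographically from a point with $z_1=0$. Then $\{t>0\}$ becomes a solid torus in $\mathbb R^3$. By conformality, $\theta_j=\lambda(x)R(x)\mathbf e_j$, with $\lambda>0$ and $R$ analytic and orthogonal.

Use the leading coefficients $R(x)\cdot P_*$. Condition 1 holds with $\zeta_0=\theta_1+2i\theta_2$ and $a$ parallel to $X_3$. Condition 2 follows from
$$(\iota_{X_3}\mathrm d\zeta_0)\wedge\zeta_0=(2\theta_2-4i\theta_1)\wedge(\theta_1+2i\theta_2)=6\,\theta_1\wedge\theta_2 .\qquad∎$$

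## 3. Approximate solutions with a pointwise lower bound

Let $D=\mathcal E$ in case (E), and $Du=(\partial^\alpha u)_{|\alpha|=d-1}$ otherwise. In every case $D$ has real constant coefficients, is homogeneous of order $d-1$, and has $r\ge4$ linearly independent components. Write $D(\zeta)$ for its $r\times m$ symbol.

For $0<t<1$ put
$$\Phi=-e^{1/t},\qquad h=t^2e^{-1/t},\qquad K=t^{-2}+2t^{-1}.$$
Both $\Phi$ and $h$ increase with $t$, and
$$h\nabla\Phi=\nabla t,\qquad h\nabla^2\Phi=\nabla^2t-K\,\nabla t\otimes\nabla t .$$
As $t\to0$, every positive power of $h$ is smaller than every power of $t$.

A smooth function on a region in $\{0<t<t_0\}$ is *tempered* if each derivative, including that of order zero, is $O(h^{-M})$ for some $M$. It is *negligible* if each derivative is $O(h^N)$ for every $N$. We use these elementary facts:

* $\Phi$ is tempered and $e^\Phi$ is negligible.
* A tempered function times a negligible one is negligible.
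* If $f$ is tempered and $|f|\ge h^M$, then $1/f$ is tempered.
* A negligible function extends smoothly by zero to $t\le0$.

**Proposition 4.** *Let $A$ be sheared on $U$, let $t$ be adapted, and let $V\Subset U$ be open. For some $t_0>0$ and $M$ there is a smooth function $w$ on $V\cap\{0<t<t_0\}$, real if $A$ is real, such that*
$$e^{-\Phi}w\ \text{is tempered},\qquad e^{-\Phi}Aw\ \text{is negligible},\qquad |Dw|\ge h^Me^{\Phi}.\tag{1}$$

*Proof.* Fix $V\Subset V_1\Subset U$. All estimates are uniform for $y\in\overline{V_1}$ with $t(y)>0$ sufficiently small. The constants $c>0$ and $M$ may change from line to line.

**Step 1. The curve near the tangency.** The vector $\nabla t$ lies in $a^\perp$, which is spanned by $\operatorname{Re}\zeta_0$ and $\operatorname{Im}\zeta_0$. After multiplying $\zeta_0$ by a complex function we may therefore assume
$$\zeta_0=\nabla t+i\xi,\qquad \xi\text{ real}.$$
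Condition 2 gives $\iota_a\mathrm d\xi\neq0$. Let $(\eta_1,\eta_2,a)$ be the basis dual to $(\nabla t,\xi,a)$. Then
$$\Sigma:=\mathrm d\xi(a,\eta_1+i\eta_2)\ne0 .$$

The vector $p_\zeta(x,\zeta_0)$ is a nonzero multiple of $a$. By the implicit function theorem, $\mathcal X_x$ is parametrized near $\zeta_0$ by
$$z(x,s)=(1+s)\nabla t+i\xi+g(x,s)\,a .$$
Here $g=s^k(\gamma(x)+O(s))$ is smooth in $x$ and holomorphic for small $s$, and $\gamma\ne0$.

Put $v=p_\zeta/(a\cdot p_\zeta)$, evaluated at $(x,z)$. Then $v\cdot a=1$. Differentiating $p(x,z)=0$ in $s$ gives $v\cdot\nabla t=-g_s$, and Euler's identity gives $v\cdot z=0$. Hence
$$v=a-g_s(\eta_1+i\eta_2)+O(|s|^k).$$
Since $2k-2\ge k$, it follows that
$$\mathrm d\xi(\operatorname{Re}v,\operatorname{Im}v)=-\operatorname{Im}(g_s\Sigma)+O(|s|^k).\tag{2}$$

**Step 2. Frequencies.** For a unit vector $\ell\in\mathbb R^r$ consider the row vector
$$F_{y,\ell}(s)=\ell^TD(z)\operatorname{adj}P(y,z),\qquad z=z(y,s).$$
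It is not identically zero. Otherwise the entries of $\ell^TD(\zeta)\operatorname{adj}P(y,\zeta)$, which have degree $md-1$, would vanish at infinitely many points of an irreducible curve of degree $md$. They would then vanish identically. Multiplying by $P$ would give $\ell^TD(\zeta)\equiv0$, which is false.

By compactness there is an integer $J$ such that $\max_{n<J}|F^{(n)}_{y,\ell}(0)|\ge c$ for all $y$ and $\ell$.

Fix $y$ and put $\delta=t(y)^3$. The $2k$ solutions of $\gamma s_*^k=\pm i$ form a regular polygon. Their $(k-1)$-th powers form a regular polygon with $2k/\gcd(2,k-1)\ge3$ vertices. So one solution satisfies
$$-\operatorname{Im}(k\gamma s_*^{k-1}\Sigma)\ge c .$$
Writing $g=\gamma\tilde s^k$ with $\tilde s=s+O(s^2)$, we find points $s_j=j\delta s_*+O(\delta^2)$, $1\le j\le J$, such that
$$\operatorname{Re}g(y,s_j)=0,\qquad -\operatorname{Im}\big(g_s(y,s_j)\Sigma\big)\ge c\,\delta^{k-1}.\tag{3}$$

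Put $\mu_j=(1+\operatorname{Re}s_j)^{-1}$ and $\zeta_j=\mu_jz(y,s_j)$. Then
$$p(y,\zeta_j)=0,\qquad \operatorname{Re}\zeta_j=\nabla t(y).$$
Let $b_j$ be a unit vector in $\ker P(y,\zeta_j)$.

The numbers $s_j/\delta$ are bounded and uniformly separated. Lagrange interpolation, applied to the Taylor polynomial of $F_{y,\ell}$ of degree $J-1$, gives
$$\max_j|F_{y,\ell}(s_j)|\ge c\delta^{J-1}-O(\delta^J).$$
The columns of $\operatorname{adj}P(y,\zeta_j)$ are bounded multiples of $b_j$. Therefore
$$\max_j|\ell\cdot D(\zeta_j)b_j|\ge t(y)^M\quad\text{for every unit }\ell\in\mathbb R^r.\tag{4}$$

**Step 3. Hessians.** In this step and the next, $t$ and $h$ in estimates are evaluated at $y$. Let $H_0=h\nabla^2\Phi(y)$. We claim that for each $j$ there is a complex symmetric matrix $H$ with
$$Hp_\zeta+p_x=0\ \text{ at }(y,\zeta_j),\qquad \operatorname{Re}H\le H_0-t^MI,\qquad \|H\|\le t^{-M}.\tag{5}$$

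Put $f=H_0v+p_x/(a\cdot p_\zeta)$, evaluated at $(y,\zeta_j)$. Differentiating $p(x,z(x,s))=0$ in $x$ and using homogeneity gives
$$f_l=(H_0v)_l-\mu_j\,v\cdot\partial_{x_l}z .$$
In $\operatorname{Re}(\bar v\cdot f)$ the terms containing $\nabla^2t$ cancel, because $\bar v\cdot(\nabla^2t)v$ is real and $\mu_j(1+\operatorname{Re}s_j)=1$. Also $\partial_x(ga)=O(\delta^k)$. Thus
$$\operatorname{Re}(\bar v\cdot f)=\mu_j\,\mathrm d\xi(\operatorname{Re}v,\operatorname{Im}v)-K|g_s|^2+O(\delta^k)\ \ge\ c\,\delta^{k-1}.$$
The inequality follows from (2), (3) and $K|g_s|^2=O(t\,\delta^{k-1})$.

Let $\varrho=|f-v|/|f+v|$. Since $|f|=O(t^{-2})$, we have
$$1-\varrho^2=\frac{4\operatorname{Re}(\bar v\cdot f)}{|f+v|^2}\ge t^M.$$
Let $\alpha,\beta$ be unit vectors in the directions of $f+v$ and $f-v$, with $\beta$ arbitrary if $f=v$. The pairs $(\alpha,\bar\beta)$ and $(\beta,\bar\alpha)$ have the same Gram matrix. So some unitary $U_0$ maps the first pair to the second, and then $U_0\alpha=U_0^T\alpha=\beta$.

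The symmetric matrix $Y=\frac\varrho2(U_0+U_0^T)$ satisfies $\|Y\|\le\varrho$ and $Y(f+v)=f-v$. Hence $G=(I+Y)(I-Y)^{-1}$ is symmetric, $Gv=f$, and $\|G\|\le2/(1-\varrho)$. Moreover
$$\operatorname{Re}G=(I-Y^*)^{-1}(I-Y^*Y)(I-Y)^{-1}\ge\tfrac14(1-\varrho^2)I .$$
So $H=H_0-G$ satisfies (5).

**Step 4. Wave packets.** We claim that for every $N\ge1$ there is $\tau_N>0$ with the following property. If $0<t(y)<\tau_N$, there are functions $W_{y,j}\in C_c^\infty(B(y,h^{2/5}))$, $1\le j\le J$, such that
$$|\partial^\alpha W_{y,j}|\le h^{-|\alpha|-1}e^\Phi,\qquad |\partial^\alpha AW_{y,j}|\le h^Ne^\Phi\qquad(|\alpha|\le N),\tag{6}$$
$$|h^{d-1}e^{-\Phi}DW_{y,j}-D(\zeta_j)b_j|\le h^{1/2}\quad\text{on }B(y,h^2).\tag{7}$$

We first work with formal power series in $x-y$. After relabelling coordinates, $|\partial p/\partial\zeta_1|\ge c$ at $(y,\zeta_j)$, where $\partial/\partial\zeta_1$ is the derivative in the first covector coordinate.

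Solve $p(x,\nabla\psi)=0$ with $\nabla\psi(y)=\zeta_j$, prescribing $\psi$ on the plane $x_1=y_1$ to equal
$$\zeta_j\cdot(x-y)+\tfrac12(x-y)\cdot H(x-y).$$
The Hessian of $\psi$ at $y$ is $H$. Indeed, it is determined by its tangential block and the first equation of (5).

Treating $h$ as an independent parameter, write
$$h^de^{-\psi/h}Ae^{\psi/h}=\mathsf P+hT_1+\dots+h^dT_d .$$
Here $\mathsf P=P(x,\nabla\psi)$, and $T_1=\sum_l(\partial P/\partial\zeta_l)(x,\nabla\psi)\,\partial_l$ plus a term of order zero.

The matrix $\mathsf P$ has determinant zero and an invertible minor of size $m-1$. Its right and left kernels are therefore generated by single vectors $\mathsf r$ and $\mathsf l$, and $\mathsf Pb=f'$ is solvable exactly when $\mathsf lf'=0$. By Jacobi's formula, the scalar operator $\varphi\mapsto\mathsf lT_1(\varphi\mathsf r)$ is an invertible series times $p_\zeta\cdot\nabla$, plus a term of order zero. The plane $x_1=y_1$ is noncharacteristic for it.

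We can thus solve the transport equations
$$\mathsf Pb^{(n)}+T_1b^{(n-1)}+\dots+T_db^{(n-d)}=0\qquad(n\ge0)$$
recursively, with $b^{(0)}(y)=b_j$ and $b^{(n)}=0$ for $n<0$. At each stage the $\mathsf r$-component of $b^{(n)}$ is chosen to make the next equation solvable.

These recursions divide only by $\partial p/\partial\zeta_1$ and the chosen minor, evaluated at $(y,\zeta_j)$. Both are uniformly bounded below. Hence every Taylor coefficient of $\psi$ and $b^{(n)}$ is a polynomial in $H$ with uniformly bounded coefficients. By (5), it is bounded by a power of $1/t$.

Take $N'=3(2N+d+1)$ and truncate all these series at degree $N'+d$. Fix $\chi\in C_c^\infty(B(0,1))$ equal to $1$ on $B(0,\frac12)$, and set
$$W_{y,j}=\chi\big(h^{-2/5}(x-y)\big)\,e^{\Phi(y)+\psi/h}\sum_{n\le N'}h^nb^{(n)} .$$
Below, $M'$ denotes exponents that may depend on $N$.

On $B(y,h^{2/5})$ we have $h(x)/h(y)\to1$ as $t\to0$, and $h|\nabla^3\Phi|=O(t^{-4})$. Since $\operatorname{Re}\zeta_j=h\nabla\Phi(y)$, (5) gives on this ball, for $t$ small in terms of $N$,
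$$\Phi(y)+\frac{\operatorname{Re}\psi(x)}h-\Phi(x)\le\frac{-\frac12t^M|x-y|^2+t^{-M'}|x-y|^3}{h}\le-\frac{t^M|x-y|^2}{4h}.$$

Each derivative of the exponential or the cutoff costs at most $t^{-M'}h^{-1}$. This proves the first bound in (6).

In $\partial^\alpha AW_{y,j}$, the terms that differentiate $\chi$ carry the factor $\exp(-t^Mh^{-1/5}/16)$, which is smaller than every power of $h$. By the transport equations, the other terms are bounded by $t^{-M'}h^{2N'/5-d-|\alpha|}e^\Phi$. This proves the second bound.

On $B(y,h^2)$ both $\psi/h$ and $\Phi(x)-\Phi(y)$ are $O(h)$. So the left side of (7) is $O(t^{-M'}h)$, and the claim follows.

**Step 5. A random sum.** Fix a small $\tau<\tau_1$ and put $V_1^+=V_1\cap\{0<t<\tau\}$. Choose a maximal set of points $y\in V_1^+$ for which the balls $B(y,h(y)^2/4)$ are disjoint. Since $h$ varies slowly:

* the balls $B(y,h(y)^2)$ cover $V_1^+$;
* each $x$ lies in at most $h(x)^{-5}$ of the balls $B(y,h(y)^{2/5})$;
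* for each $\epsilon>0$, only finitely many $y$ have $t(y)\ge\epsilon$.

Choose integers $N(y)\ge1$ with $t(y)<\tau_{N(y)}$ and $N(y)\to\infty$ as $t(y)\to0$. Using the packets of order $N(y)$ at $y$, put
$$w=\sum_{y}\sum_{j=1}^Jc_{y,j}W_{y,j},\qquad |c_{y,j}|\le1 .$$
By (6), the first two assertions of (1) hold for every choice of coefficients. Moreover $F=e^{-\Phi}\operatorname{Re}Dw$ satisfies $|\nabla F|\le h^{-M_1}$ for some $M_1\ge0$.

Now take the $c_{y,j}$ independent and uniformly distributed in the unit disc. Given $x\in V_1^+$, pick $y$ with $|x-y|<h(y)^2$, and condition on all coefficients belonging to other centres. Then $F(x)\in\mathbb R^r$ is an affine function of $(c_{y,j})_j\in\mathbb R^{2J}$.

By (4) and (7), its linear part is onto and has all $r$ singular values at least $h(x)$. Hence
$$\Pr\big(|F(x)|\le\epsilon\big)=O\big((\epsilon/h(x))^r\big).$$
Since $r\ge4$, we get $\mathbb E|F(x)|^{-7/2}=O(h(x)^{-7/2})$. By Fubini's theorem, we can fix coefficients for which
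$$\int_{V_1^+}h^4|F|^{-7/2}\,dx<\infty .$$

Let $x\in V$ with $t(x)>0$ small, and suppose $|F(x)|\le\epsilon$, where $0<\epsilon\le1$. Then $|F|\le2\epsilon$ on the ball of radius $\epsilon h(x)^{M_1+1}$ about $x$. Integrating over this ball gives
$$h(x)^{3M_1+7}\epsilon^{-1/2}=O(1).$$
Therefore $|F(x)|\ge c\,h(x)^{6M_1+14}$, which proves the third assertion of (1). If $A$ is real, replace $w$ by $\operatorname{Re}w$. ∎

## 4. Proof of Theorem A

For vectors $Y$ and $E\neq0$ in a real or complex inner product space, with $E^*Y$ real, put
$$\Gamma[Y,E]=\frac{YE^*+EY^*}{|E|^2}-\frac{(E^*Y)\,EE^*}{|E|^4}.$$
This map is self-adjoint and sends $E$ to $Y$.

By Lemma 2 we may assume that $A$ is sheared near $x_0\in O$, with $t$ adapted and $t(x_0)=0$. After a rotation, $\partial_lt>0$ for $l=1,2,3$ on a small ball $V$ about $x_0$. Take $w$ from Proposition 4. It is negligible, so it extends smoothly by zero to $t\le0$. By (1), its support near $x_0$ is exactly $\{t\ge0\}$.

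Fix $\chi_1\in C_c^\infty(V\cap\{t<t_0\})$ equal to $1$ near $x_0$, and put
$$I_lf(x)=\int_{-\infty}^0(\chi_1f)(x+s\mathbf e_l)\,ds .$$
Then $\partial_lI_lf=f$ near $x_0$. The integral involves only points where $t\le t(x)$, and $h$ and $\Phi$ increase with $t$. So for $n=1,2$, if $f$ vanishes for $t\le0$ and $e^{-n\Phi}f$ is negligible, the same is true of $I_lf$.

We now correct $A$ so that it annihilates $w$ near $x_0$.

**Case (G).** Add the operator of order $d-1$
$$\varphi\longmapsto-\frac{\overline{Dw}\cdot D\varphi}{|Dw|^2}\,Aw .\tag{8}$$
It is real if $A$ is real.

**Case (E).** Let $\Theta$ be the diagonal matrix with entries $-I_l((Aw)_l)$, so that $\operatorname{div}\Theta=-Aw$ near $x_0$. Add $\Gamma[\Theta,\mathcal Ew]$ to $C$. This adds $\operatorname{div}\Theta$ to $Aw$.

**Case (S).** Here $Dw=w$. Put
$$X=2|w|^{-2}I_1\big(\operatorname{Im}(w^*Aw)\big)\,\mathbf e_1,\qquad B_0=-i\big(X\cdot\nabla+\tfrac12\operatorname{div}X\big).$$
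The operator $B_0$ is formally symmetric, and
$$\operatorname{Im}(w^*B_0w)=-\tfrac12\operatorname{div}(|w|^2X).$$
So $w^*(A+B_0)w$ is real near $x_0$. Add $B_0+\Gamma[-(A+B_0)w,w]$ to $A$.

By (1), the coefficients of (8), the two fields $\Gamma$, and $X$ are negligible, because the factors $e^\Phi$ cancel. Extended by zero, they are smooth and vanish to infinite order at $x_0$.

Multiply each of them by $\chi((x-x_0)/\epsilon)$, with $\chi$ as in Step 4. By infinite-order vanishing, the products tend to zero in $C^\infty$ as $\epsilon\to0$. For small $\epsilon$ the resulting operator $\tilde A$ lies in the given class, and $\tilde Aw=0$ on $B(x_0,\epsilon/2)$. ∎

## 5. Proof of Theorem B

We take the stress as the unknown. For a field $\sigma$ with values in $\mathbb S$, put
$$Q(\sigma)=-\sigma:\nabla\operatorname{div}\sigma .$$
Let $u=-\operatorname{div}\sigma$ and $E=\mathcal Eu$, so that $Q(\sigma)=\sigma:E$. Wherever $Q(\sigma)>0$, the map
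$$C_\sigma=\frac{\sigma\otimes\sigma}{\sigma:E}+I-\frac{E\otimes E}{|E|^2}\tag{9}$$
is symmetric and positive definite on $\mathbb S$, and $C_\sigma E=\sigma$. Hence $-L_{C_\sigma}u=u$ there. The next lemma lets us make $Q$ positive.

**Lemma 5.** *Let $\sigma$ be smooth near a closed ball $\overline{B'}$, and let $n$ be a constant unit vector with $\sigma n\ne0$ on $\overline{B'}$. Let $\varphi\in C_c^\infty(B')$ be real. There are smooth fields $\sigma_\lambda$, equal to $\sigma$ outside $\operatorname{supp}\varphi$, such that $\sigma_\lambda\to\sigma$ and $Q(\sigma_\lambda)\to Q(\sigma)+\varphi^2$ uniformly as $\lambda\to\infty$.*

*Proof.* For $f\in\mathbb R^3$ let
$$[f]=fn^T+nf^T-(f\cdot n)\,nn^T\in\mathbb S,$$
so that $[f]n=f$. Choose smooth orthonormal fields $f_1,f_2$ on $B'$ perpendicular to $\sigma n$, and put
$$S_1(x,\theta)=\varphi\,[f_1\cos\theta+f_2\sin\theta].$$
Let $S_2(x,\theta)$ be a combination of $\cos\theta$ and $\sin\theta$, to be chosen. With $\theta=\lambda n\cdot x$, set
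$$\sigma_\lambda=\sigma+\lambda^{-1}S_1+\lambda^{-2}S_2 .$$
Then
$$\nabla\operatorname{div}\sigma_\lambda=\nabla\operatorname{div}\sigma-\lambda(S_1n)n^T+G-(S_2n)n^T+O(\lambda^{-1}).$$
Here $G(x,\theta)$ consists of mixed derivatives $\partial_x\partial_\theta S_1$. It is a combination of $\cos\theta$ and $\sin\theta$, supported in $\operatorname{supp}\varphi$.

Since $\sigma n\cdot S_1n=0$ and $|S_1n|^2=\varphi^2$, we obtain
$$Q(\sigma_\lambda)=Q(\sigma)+\varphi^2-\sigma:G+\sigma n\cdot S_2n+O(\lambda^{-1}).$$
Take $S_2=(\sigma:G)\,[\sigma n]/|\sigma n|^2$. ∎

*Proof of Theorem B.* Let $C_0$, $t$ and $\Omega$ be given by Lemma 3 in case (E), and put $A=L_{C_0}+1$. Proposition 4 gives a real $w$ on a full inner collar of $\partial\Omega$. Put
$$\sigma_0=C_0\,\mathcal Ew,\qquad u_0=-\operatorname{div}\sigma_0=w-Aw .$$
By (1), $|\mathcal Eu_0|\ge\frac12h^Me^\Phi$ for small $t$. So the second term in
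$$C_1=C_0+\Gamma[C_0\,\mathcal E(Aw),\ \mathcal Eu_0]$$
is negligible, and $C_1\mathcal Eu_0=\sigma_0$. Extend $C_1$ by $C_0$ to $t\le0$. It is then a smooth elasticity tensor near $\partial\Omega$. In particular, on a smaller inner collar,
$$Q(\sigma_0)=C_1\mathcal Eu_0:\mathcal Eu_0>0 .$$

Since $\dim\mathbb S=6>3$, general position gives a smooth nowhere vanishing field $\sigma_1:\Omega\to\mathbb S$ equal to $\sigma_0$ near $\partial\Omega$. The set $\{Q(\sigma_1)\le0\}$ is compact in $\Omega$.

Cover this set by finitely many balls $B_i\Subset\Omega$, each with a unit vector $n_i$ such that $\sigma_1n_i\neq0$ on $\overline{B_i}$. Choose $\varphi_i\in C_c^\infty(B_i)$ with
$$Q(\sigma_1)+\sum_i\varphi_i^2>0\quad\text{on }\Omega .$$
Apply Lemma 5 in these balls, one after another. Uniform closeness preserves the conditions $\sigma n_i\ne0$. We obtain a field $\sigma$ with $Q(\sigma)>0$ throughout $\Omega$ and $\sigma=\sigma_0$ near $\partial\Omega$.

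Let $u=-\operatorname{div}\sigma$, extended by zero. It is smooth, because it equals the negligible function $u_0$ near $\partial\Omega$. Also $\mathcal Eu\ne0$ in $\Omega$, because $Q(\sigma)>0$.

On a thin inner collar, both $C_1$ and the tensor $C_\sigma$ of (9) send $\mathcal Eu$ to $\sigma$. Join them there by a convex combination. This gives a smooth elasticity tensor $C$ near $\overline\Omega$ with $-L_Cu=u$.

A dilation and a translation move $\overline\Omega$ into $B$. Multiplying $C$ by a positive constant makes the eigenvalue $\omega^2$. Finally, interpolate convexly between $C$ and $C_\infty$ outside $\overline\Omega$, where $u=0$. ∎

## 6. Proof of Theorem C

For an elliptic operator $A$ on $\overline\Omega$, let $\mathcal N(A)$ be its kernel in $H^d(\Omega)$. Then $Z_0(A)=\mathcal N(A)\cap H_0^d(\Omega)$. We use three standard facts; for the first two see [BDZZ, §§2.4, 3.1].

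* $Z_0(A)$ is finite-dimensional, and $A:H^d(\Omega)\to L^2(\Omega)$ has range $Z_0(A^t)^\perp$.
* The Calderón projection fixes the Cauchy data $\rho v$ of $v\in H^d(\Omega)$ exactly when $\rho v\in\rho\,\mathcal N(A)$.
* $\mathcal N(A)$ is infinite-dimensional, since the Calderón projection has principal symbol of rank $md/2>0$.

All operators in this section are real, so we may work with real functions.

### Part (a)

Let $A=L_C+\omega^2$, which is formally symmetric, and let $u$ be as in Theorem B.

The kernel of $\mathcal E$ is finite-dimensional. So some $f\in\mathcal N(A)$ has $\mathcal Ef\notin\mathcal E(Z_0(A))$. Choose $\Theta\in C_c^\infty(\Omega;\mathbb S)$ that is $L^2$-orthogonal to $\mathcal E(Z_0(A))$ but not to $\mathcal Ef$.

Then $\operatorname{div}\Theta\perp Z_0(A)$, so $Av=\operatorname{div}\Theta$ has a solution $v\in H^2(\Omega)$. It is smooth in $\Omega$. Since $\mathcal Eu\ne0$ on $\operatorname{supp}\Theta$, the formula
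$$C^\epsilon=C-\epsilon\,\Gamma[\Theta,\ \mathcal Eu+\epsilon\,\mathcal Ev]$$
defines elasticity tensors for small $\epsilon$, analytic in $\epsilon$. They satisfy
$$(L_{C^\epsilon}+\omega^2)(u+\epsilon v)=\epsilon Av-\epsilon\operatorname{div}\Theta=0 .$$
As $\rho u=0$, the Calderón projection $\Pi_\epsilon$ fixes $\rho v$ for every small $\epsilon\ne0$.

Suppose $\Pi_0$ also fixed $\rho v$. Then $v-v_0\in H_0^2(\Omega)$ for some $v_0\in\mathcal N(A)$. Green's formula would give
$$\langle\operatorname{div}\Theta,f\rangle=\langle A(v-v_0),f\rangle=0,$$
contrary to the choice of $\Theta$. So $\Pi_\epsilon\rho v$ does not converge to $\Pi_0\rho v$. ∎

### Part (b)

Real elliptic symbols exist in both cases. For $(4,1)$ take multiplication by the imaginary quaternion $\zeta$, and for $(1,4)$ take $(\zeta\cdot\zeta)^2$. Let $A_0$ be the analytic operator with the leading coefficients of Lemma 3 and no lower-order terms.

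**An operator with a compactly supported solution.** Take the real function $w$ of Proposition 4 near $\partial\Omega$. Since $r>3$, jet transversality gives a smooth $u_1$ on $\Omega$, equal to $w$ near $\partial\Omega$, with $Du_1\neq0$ everywhere.

We use Whitney's approximation theorem [W]. For every positive continuous function $\epsilon(x)$ on $\Omega$, it gives a real-analytic $u$ on $\Omega$ with
$$|\partial^\alpha(u-u_1)(x)|<\epsilon(x)\quad\text{for }|\alpha|\le1/\epsilon(x).$$
Take $\epsilon\le e^{2\Phi}$ near $\partial\Omega$, and small enough everywhere that $Du\ne0$. Then $u$ also satisfies (1), and it extends smoothly by zero.

Add to $A_0$ the correction (8), formed with $A_0$ and $u$. We obtain a smooth elliptic operator $A_1$ on $\mathbb R^3$ with $A_1u=0$. It is analytic in $\Omega$ and equals $A_0$ outside $\Omega$.

**Removing the inner solutions of the adjoint.** Define
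$$Tf=u\nabla f-f\nabla u\quad(m=1),\qquad Tf=|u|^2f-(u\cdot f)u\quad(m=4).$$
Let $\Lambda$ range over real polynomial matrices of size $1\times3$ or $4\times4$, respectively. Every operator $A_1+\Lambda T$ has the properties just listed for $A_1$. Among these operators, choose $A$ so that $\dim Z_0(A^t)$, computed on $\overline\Omega$, is least.

We claim that $\Lambda Tf\in\operatorname{ran}A$ for all $\Lambda$ and all $f\in\mathcal N(A)$. Suppose not, and let $\mathcal H$ be a closed complement of $\mathcal N(A)$ in $H^d(\Omega)$. Consider the maps
$$\mathcal H\oplus\mathbb R\to L^2(\Omega),\qquad(\varphi,c)\mapsto(A+\epsilon\Lambda T)(\varphi+cf/\epsilon).$$
As $\epsilon\to0$ they converge in norm to $(\varphi,c)\mapsto A\varphi+c\Lambda Tf$. This limit is injective, with closed range of codimension $\dim Z_0(A^t)-1$. So $A+\epsilon\Lambda T$ has a smaller cokernel than $A$ for small $\epsilon\ne0$. This contradicts minimality and proves the claim.

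Now suppose $0\ne v\in Z_0(A^t)$, and let $f\in\mathcal N(A)$. By the claim, $\int_\Omega v\cdot\Lambda Tf=0$ for every $\Lambda$. Hence $v\otimes Tf=0$. By analytic elliptic regularity, $v$ and $f$ are analytic in $\Omega$, so $Tf=0$.

On a ball where $u\ne0$, this gives $f=\kappa u$ for a real function $\kappa$. If $m=1$, the equation $Tf=0$ says that $\kappa$ is constant. If $m=4$, then
$$0=A(\kappa u)=P(x,\nabla\kappa)u,$$
and $\kappa$ is constant by ellipticity. By analyticity, $\mathcal N(A)=\mathbb Ru$. This contradicts $\dim\mathcal N(A)=\infty$, so $Z_0(A^t)=0$ on $\overline\Omega$.

**Unique continuation for the adjoint.** Let $\mathcal M\supset\overline\Omega$ be open and connected. Suppose $A^tv=0$ on $\mathcal M$ and $v$ vanishes on a nonempty open set. The function $v$ is smooth, and it is analytic on each of the connected sets $\Omega$ and $\mathcal M\setminus\overline\Omega$. So it vanishes on one of them.

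If $v$ vanishes on $\mathcal M\setminus\overline\Omega$, it is an inner solution on $\overline\Omega$, and so $v=0$.

If $v$ vanishes on $\Omega$, then $A_0^tv=0$ on $\mathcal M$, because $A^t-A_0^t$ is supported in $\overline\Omega$. So $v$ is analytic on $\mathcal M$, and again $v=0$. ∎
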